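\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\go}{{\mathring g}}
\newcommand{\ext}{{\rm d}}
\newcommand{\Vol}{\ext{\rm Vol}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\Lie}{{\mathcal L}}
\newcommand{\DN}{{\mathscr N}}
\newcommand{\sH}{{\sf H}}
\newcommand{\sL}{{\sf L}}
\newcommand{\sF}{{\sf F}}
\newcommand{\bb}{{\sf b}}
\newcommand{\ee}{{\bf e}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\ind}{\operatorname{ind}}
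\newcommand{\supp}{\operatorname{supp}}
\newcommand{\fp}{\operatorname{f.p.}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Yang--Mills boundary data determine the bulk]{The Yang--Mills Dirichlet-to-Neumann map determines a conformally compact manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirichlet-to-Neumann map of the non-abelian Yang--Mills equations determines a smooth conformally compact manifold of dimension at least five up to isometry, and one of dimension four up to conformal diffeomorphism. The only hypothesis is the cohomological one under which the map is defined. It suffices to prescribe small connections on one open piece of the boundary and to measure the current on another, possibly disjoint, piece. Up to a constant scale, the conclusion survives the loss of any finite number of Taylor coefficients of the map. Consequently the renormalized Yang--Mills action also determines the bulk. The proof shows that the boundary data fix the Morse index of abelian solutions of arbitrary strength. A Weyl law for this index then gives a non-polynomial local functional of Maxwell fields, from which the manifold is recovered.
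\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\mathfrak g$ be the Lie algebra of a compact group, with a fixed invariant inner product. On a Riemannian manifold, a $\mathfrak g$-valued one-form $A$ with curvature $F_A$ has Yang--Mills action
$$
S[A]:=\frac12\int|F_A|^2\,\Vol\,,
$$
and the critical points of $S$ solve
\begin{equation}\label{YM}
\ext_A^*F_A=0\,.
\end{equation}
In the AdS/CFT correspondence this equation is posed on a conformally compact manifold. The dependence of the solution on its boundary value is read as the set of correlation functions of a conserved current at infinity~\cite{Witten}. The premise of the correspondence is that boundary quantities of this kind encode the interior. We prove that for classical non-abelian Yang--Mills theory they do.

\smallskip

Let $M$ be a compact, connected, oriented $d$-manifold with boundary $\Sigma\neq\emptyset$, interior $M_+$ and defining function $r$. A metric $\go$ on $M_+$ is {\it conformally compact} if $g=r^2\go$ extends to a smooth metric on $M$. It is {\it asymptotically hyperbolic} if moreover $|\ext r|_g=1$ on $\Sigma$. We assume throughout that
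\begin{equation}\label{standing}
d\geq4\,,\qquad H^1(M,\Sigma;{\mathbb R})=0\,.
\end{equation}
The second condition says that the trivial connection is a non-degenerate solution of~\eqref{YM}. Usula~\cite{Usula} showed that every small connection $\bar A$ on the trivial bundle over $\Sigma$ then extends to a small solution $A$, unique up to gauge. Gover, Latini, Waldron and Zhang~\cite{GLWZ} found the asymptotics of solutions. The terms of order less than $r^{d-3}$, and a logarithmic obstruction, are local in $\bar A$. The coefficient of $r^{d-3}$ is a non-local electric field, and it defines their {\it Dirichlet-to-Neumann map}. They also introduced the {\it renormalized action}; see also~\cite{GLWZ2}.

We use these two objects in the following form. Let $\rho$ be a defining function equal to the $g$-distance from $\Sigma$ near $\Sigma$. For a $\mathfrak g$-valued one-form $b$ on $\Sigma$, let $\tilde b$ be an extension that is tangential and independent of $\rho$ near $\Sigma$. Put
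\begin{equation}\label{DN}
\langle\DN(\bar A),b\rangle:=\fp\int_{\rho>\varepsilon}\langle F_A,\ext_A\tilde b\rangle\,\Vol(\go)\,,\qquad
S^{\rm ren}(\bar A):=\fp\frac12\int_{\rho>\varepsilon}|F_A|^2\,\Vol(\go)\,,
\end{equation}
where $\fp$ is the constant term in the expansion as $\varepsilon\to0$. Thus $\DN(\bar A)$ is the renormalized electric flux through $\Sigma$. On a Poincar\'e--Einstein manifold it is a fixed multiple of the Neumann coefficient of~\cite[Section 7.3]{GLWZ} plus a local polynomial in $\bar A$; see Section~\ref{solutions}.

\begin{problem}\label{problem}
Let $\Gamma$ and $\Gamma'$ be non-empty open subsets of $\Sigma$. Determine $(M,\go)$ from the restriction to $\Gamma'$ of $\DN(\bar A)$, known for all small $\bar A$ compactly supported in $\Gamma$.
\hfill$\blacksquare$
\end{problem}

In the following statements $(M_1,\go_1)$ and $(M_2,\go_2)$ are conformally compact $d$-manifolds obeying~\eqref{standing}, and $\Gamma\cup\Gamma'$ is identified with an open subset of each boundary. No other relation between the manifolds, or between their conformal infinities, is assumed. The sets $\Gamma$ and $\Gamma'$ may be equal, overlapping or disjoint.

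\begin{theorem}\label{main}
Let $\mathfrak g$ be non-abelian. Suppose that $\DN_1(\bar A)=\DN_2(\bar A)$ on $\Gamma'$ for all sufficiently small smooth $\bar A$ compactly supported in $\Gamma$. Then there is a diffeomorphism $\Psi:M_1\to M_2$, smooth up to the boundary and equal to the identity on $\Gamma\cup\Gamma'$, which is conformal if $d=4$ and obeys
$$
\Psi^*\go_2=\go_1
$$
if $d\geq5$.
\end{theorem}

\noindent
In dimension four Equation~\eqref{YM} depends only on the conformal class, so nothing more can be expected. In that dimension the theorem is a statement about arbitrary compact Riemannian manifolds with boundary that satisfy~\eqref{standing}.

The map $\DN$ is analytic, and its Taylor coefficients at $\bar A=0$ are the tree-level correlation functions. Any finite number of them can be discarded, including the linear one.

\begin{theorem}\label{tail}
Let $\mathfrak g$ be non-abelian. Suppose that for some $N$ the Taylor coefficients of order at least $N$ of $\langle\DN_1(\bar A),b\rangle$ and $\langle\DN_2(\bar A),b\rangle$ agree, for all $\bar A$ compactly supported in $\Gamma$ and $b$ compactly supported in $\Gamma'$. Then there is a conformal diffeomorphism $\Psi:M_1\to M_2$, smooth up to the boundary and equal to the identity on $\Gamma$. If $d\geq5$, then $\Psi^*\go_2$ is a constant multiple of $\go_1$.
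\end{theorem}

\noindent
In particular, local counterterms and the choice of regulator are irrelevant. Since $\DN$ is the gradient of $S^{\rm ren}$ up to local terms, we obtain the following.

\begin{corollary}\label{action}
The conclusion of Theorem~\ref{tail} holds if $\mathfrak g$ is non-abelian and $S_1^{\rm ren}-S_2^{\rm ren}$ is a polynomial on small connections compactly supported in $\Gamma$. The map $\Psi$ is an isometry if $d\geq5$ and both metrics are asymptotically hyperbolic, or if $d=4$ and both have scalar curvature $-12$.
\end{corollary}

Problem~\ref{problem} is a relative of the anisotropic Calder\'on problem. For the Laplacian on a compact manifold, uniqueness is classical for real-analytic metrics~\cite{LU}. It was recently obtained for smooth metrics, and for connection Laplacians, with input and observation on the same patch~\cite{OA1,OA2}. For disjoint patches it fails in general, because of a conformal invariance found by Daud\'e, Kamran and Nicoleau~\cite{DKN}. Theorem~\ref{main} shows that Yang--Mills data in dimension $d\geq5$ have no such ambiguity. On asymptotically hyperbolic manifolds, the scalar scattering operator at one energy determines the boundary jet of the metric~\cite{JSB}, and there are global results for Einstein metrics~\cite{GSB} and for data at all energies~\cite{SB,HSB}. A Calder\'on problem for differential forms is studied in~\cite{JW}. In gauge theory, Ceki\'c~\cite{Cekic} recovers a Yang--Mills connection from the boundary data of its connection Laplacian, and Chen, Lassas, Oksanen and Paternain~\cite{CLOP} recover a Yang--Mills field in Minkowski space. In both works the metric is known.

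That non-linearity can help in inverse problems was shown in~\cite{KLU} and, for elliptic equations, in~\cite{FO,LLLS}. Closest to our approach is~\cite{CFO}, where data for a semilinear scalar equation are converted into spectral information on a general manifold. We use none of these uniqueness theorems.

\medskip

Our method rests on the instability of strong abelian fields discovered by Nielsen and Olesen~\cite{NO}. A real one-form $a$ on $\Sigma$ has a Maxwell extension $A_a$, with curvature $F_a$. Placed along a generator of a subalgebra $\mathfrak{su}(2)\subset\mathfrak g$, it solves~\eqref{YM} however large $a$ is. Let $\ind(a)$ be its Morse index among $\mathfrak{su}(2)$ connections with the same boundary value, counted over ${\mathbb C}$; see Section~\ref{jacobi}. Although the data of Problem~\ref{problem} involve only small fields, they determine this index.

\begin{theorem}\label{indices}
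Under the hypotheses of Theorem~\ref{tail}, $\ind_1(a)=\ind_2(a)$ for every real one-form $a$ compactly supported in $\Gamma$ with $\ext a\neq0$.
\end{theorem}

\noindent
This is proved in Section~\ref{flow}. Counting eigenvalues with a Dirichlet-to-Neumann map goes back at least to Friedlander~\cite{Fr}. With disjoint patches the difficulty is to decide in which direction an eigenvalue crosses zero. We read this direction from the response to rapidly oscillating data on $\Gamma$.

For a real two-form $F$ on Euclidean $d$-space, let $\pm i\bb_1,\dots,\pm i\bb_s$, with $\bb_1\geq\dots\geq\bb_s>0$, be its non-zero eigenvalues. The Landau density of states is
\begin{equation}\label{landau}
\nu_F(t):=\frac{2^{s-d}\pi^{-d/2}}{(d/2-s)!}\,\bb_1\cdots\bb_s\sum_{n\in{\mathbb Z}_{\geq0}^s}\Big[t-\sum_j(2n_j+1)\bb_j\Big]_+^{d/2-s}\,,
\end{equation}
where $[t]_+^0$ is $1$ for $t>0$ and $0$ otherwise. Set $\Phi(F):=\nu_F(2\bb_1)$ and $\Phi(0):=0$. Call $F$ {\it generic} if it has maximal rank, the $\bb_j$ are distinct, and no bracket in~\eqref{landau} vanishes at $t=2\bb_1$. Almost every two-form is generic.

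\begin{theorem}\label{weyl}
If $F_a(x)$ is generic for almost every $x\in M_+$, then, as $\lambda\to\infty$ through the integers,
$$
\lambda^{-d/2}\ind(\lambda a)\longrightarrow I(a):=\int_{M_+}\Phi(F_a)\,\Vol(\go)<\infty\,.
$$
\end{theorem}

\noindent
On compact subsets this follows from the magnetic Weyl law of Colin de Verdi\`ere~\cite{CdV} and Demailly~\cite{Dem}. In Section~\ref{asymptotics} we show that infinity does not contribute. The function $\Phi$ is not a polynomial, and this is what allows us to recover points.

\begin{theorem}\label{rigidity}
Suppose that $\ind_1(a)=\ind_2(a)$ for every real one-form $a$ compactly supported in $\Gamma$ with $\ext a\neq0$. Then the conclusion of Theorem~\ref{tail} holds.
\end{theorem}

\noindent
The model here is the fact that isometries between subspaces of $L^p$ come from maps of points when $p$ is not an even integer~\cite{Rudin}, as used by Markovic~\cite{Mark} for quadratic differentials. Our fields are vector-valued, so we argue instead with Gaussian random boundary data and a Poisson embedding in the sense of~\cite{LLS}. The proof is in Section~\ref{bulk}. Theorems~\ref{indices} and~\ref{rigidity} together give Theorem~\ref{tail}. Theorem~\ref{main} and Corollary~\ref{action} are deduced at the end of Section~\ref{bulk}.

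\subsection{Riemannian Conventions}

By~\eqref{standing}, $\Sigma$ is connected. Near $\Sigma$ we write $g=\ext\rho^2+h$ in coordinates $(\rho,y^j)$, and we put $w:=r^{4-d}$ and $\kappa:=r/\rho$. Norms, adjoints, covariant derivatives and the spaces $L^2$ and $W^{k,2}$ refer to $\go$ unless marked otherwise. The notation $\cO(\rho^s)$ refers to components in smooth coordinates on $M$. Thus a one-form that is $\cO(\rho^s)$ has norm $\cO(\rho^{s+1})$.

The metric $\go$ has bounded geometry. Near $\Sigma$ the function $\psi_0=-\log\rho$ obeys
\begin{equation}\label{hess}
|\ext\psi_0|=\kappa\,,\qquad\big|\nabla^2\psi_0-\kappa^2\go+\ext\psi_0\otimes\ext\psi_0\big|\leq C\rho\,.
\end{equation}
For $\Gamma\subset\Sigma$ open, $\Omega_c^1(\Gamma)$ denotes the smooth real one-forms with compact support in $\Gamma$.

\section{The Boundary Problem}

\subsection{The Hodge Laplacian}

Let $C^k_s$ be the space of one-forms $u$ such that $\rho^{-s-1}u$ lies in the H\"older space $C^{k,1/2}$ of $\go$, and let $C_s^\infty=\bigcap_kC^k_s$. For $U\subset M$ open, $\cA^s(U)$ is the Fr\'echet space of smooth tensor fields on $U\cap M_+$ that remain locally $\cO(\rho^s)$ on $U$ under any number of Lie derivatives along smooth vector fields tangent to $\Sigma$. We omit $U$ when it is clear. A {\it $0$-operator} is a polynomial in $\rho\partial_\rho$ and $\rho\partial_j$ with coefficients in $\cA^0$. We fix
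$$
\mu:=d-3-\tfrac14\,,
$$
so that $C^k_\mu\subset W^{k,2}$.

The next theorem is due to Mazzeo~\cite{MazH,MazE}; see also~\cite[Theorem C and Proposition F]{Lee} and~\cite{Usula}. The kernel of $\Delta=\ext^*\ext+\ext\ext^*$ on $L^2$ one-forms is $H^1(M,\Sigma;{\mathbb R})$, which is where~\eqref{standing} enters.

\begin{theorem}\label{mazzeo}
On one-forms, $\Delta$ is an isomorphism $\rho^sW^{2,2}\to\rho^sL^2$ for $|s|<(d-3)/2$, and $C_s^{k+2}\to C^k_s$ for $0<s<d-3$. On functions it is an isomorphism $W^{2,2}\to L^2$, and $\rho^sC^{k+2,1/2}\to\rho^sC^{k,1/2}$ for $0<s<d-1$.
\end{theorem}

These inverses agree where two of them are defined. Indeed, a test form is $\Delta v$ with $v\in C^\infty_s$ for every $s<d-3$, and one may pair either solution with it and integrate by parts. Also $\Delta^{-1}$ commutes with $\ext$ on functions and with $\ext^*$ on one-forms. Hence
\begin{equation}\label{proj}
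\ext\Delta^{-1}\ext^*\ext u=\ext u\,,\qquad u\in W^{2,2}\,.
\end{equation}

\begin{lemma}\label{conormal}
Let $0<s<d-3$.
\begin{enumerate}[(i)]
\item $\Delta^{-1}$ is continuous on one-forms in $\cA^s$. If $Z$ is a smooth vector field tangent to $\Sigma$, then $\Delta^{-1}\Lie_Z^N=\sum_{l\leq N}\Lie_Z^lB_l$ on $\cA^s$, with each $B_l$ continuous on $C_s^\infty$.
\item Let $V$ be a first order $0$-operator and let $u\in L^2(U)$ solve $\Delta u=\rho Vu$. Then $u\in\cA^\mu(U)$, and each seminorm of $u$ is bounded by a multiple of $\|u\|_{L^2(U)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X_{s,m}$ consist of the forms whose Lie derivatives of order at most $m$, along fields tangent to $\Sigma$, lie in $C_s^\infty$. Pulling $\go$ back by the flow of $Z$ gives a smooth family of conformally compact metrics. So $\Delta':=[\Lie_Z,\Delta]$ and all iterated commutators are second order $0$-operators. Theorem~\ref{mazzeo}, applied to difference quotients along the flow, shows that $\Delta^{-1}$ preserves $X_{s,1}$ and that
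$$
\Lie_Z\Delta^{-1}=\Delta^{-1}\Lie_Z-\Delta^{-1}\Delta'\Delta^{-1}\,.
$$
By induction $\Delta^{-1}$ preserves every $X_{s,m}$, and (i) follows.

For (ii), let $\chi\in C_c^\infty(U)$. Then $\Delta(\chi u)=\rho V'u$ for a first order $0$-operator $V'$ supported in $\supp\chi$. Interior estimates give $\chi u\in W^{2,2}$ and $\Delta(\chi u)\in\rho L^2$, so $\chi u\in\rho^{1/4}L^2$. By interior estimates again, $u$ is locally in $C^\infty_{-3/4}$. Each further use of Theorem~\ref{mazzeo} gains one power of $\rho$, until $u$ is locally in $X_{\mu,0}$. If $u$ is locally in $X_{\mu,m}$, then $\Delta(\chi u)\in X_{\mu+1,m}\subset X_{\mu,m+1}$, so $\chi u\in X_{\mu,m+1}$. Every step comes with an estimate.
\end{proof}

We record the tangential part of the codifferential of a two-form $f$. Let $D=\ext+iA$ with $A$ real, and put ${\mathfrak e}^j:=w\sqrt h\,h^{jl}f_{\rho l}$. Raising indices with $h$, we have
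\begin{equation}\label{ampere}
D_\rho{\mathfrak e}^j=-D_l\big(w\sqrt h\,f^{lj}\big)-r^{2-d}\sqrt h\,(D^*f)^j\,.
\end{equation}

\subsection{Global Solutions and the Dirichlet-to-Neumann Map}\label{solutions}

The recursion proving~\cite[Theorem 1.2]{GLWZ} gives a tangential one-form
$$
\hat A(\bar A)=\chi(\rho)\big(\bar A+\rho A^{(1)}+\dots+\rho^{d-4}A^{(d-4)}\big)\quad\mbox{with}\quad\ext_{\hat A}^*F_{\hat A}\in\rho^{d-3}C^\infty(M)\,.
$$
Here $\chi$ is a collar cutoff. Each $A^{(l)}$ is a polynomial differential expression in $\bar A$, built with the Lie bracket and without constant term. Write $\hat a$ for the same construction applied to a real one-form $a$, and define
$$
\alpha_a:=-\Delta^{-1}\ext^*\ext\hat a\in\cA^\mu\,,\qquad A_a:=\hat a+\alpha_a\,,\qquad F_a:=\ext A_a\,.
$$
Since $\ext^*\alpha_a=0$, we have $\ext^*F_a=0$. By~\eqref{proj}, $F_a$ does not depend on $\chi$. The maps $a\mapsto A_a$ and $a\mapsto F_a$ are continuous from $C^\infty(\Sigma)$ to $\cA^0$. For the normal components of $F_a$ when $d=4$, this follows by integrating~\eqref{ampere}; the other cases are immediate. The tangential part of $F_a$ has boundary value $\ext a$.

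Extend $a\mapsto\alpha_a$ linearly to $\mathfrak g$-valued forms and put $A^\flat(\bar A):=\hat A(\bar A)+\alpha_{\bar A}$. We look for $A=A^\flat(\bar A)+\alpha$, with $\alpha\in C^2_\mu$, solving
\begin{equation}\label{fixed}
\ext_A^*F_A+\ext_A\ext_A^*\alpha=0\,.
\end{equation}
If $\bar A$ takes values in a line in $\mathfrak g$, then $\alpha=0$ is a solution. The existence statement below is that of~\cite{Usula}, with a more accurate first approximation.

\begin{proposition}\label{existence}
For smooth $\bar A$ that is small in $C^k(\Sigma)$, with $k$ large and fixed, Equation~\eqref{fixed} has a unique small solution $\alpha$. It depends analytically on $\bar A$, and $A$ solves~\eqref{YM}. The finite parts in~\eqref{DN} exist for all pairs $(\bar A,\alpha)$ and are polynomial in the pair. On solutions, the gradient of $S^{\rm ren}$ differs from $\DN$ by a local polynomial in $\bar A$.
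\end{proposition}

\begin{proof}
The left side of~\eqref{fixed} is a continuous polynomial map into $C^0_\mu$ whose $\alpha$-derivative at the origin is $\Delta$. The analytic implicit function theorem applies, and $\alpha$ is smooth on $M_+$ by ellipticity. Applying $\ext_A^*$ gives $\ext_A^*\ext_A(\ext_A^*\alpha)=0$. Thus $|\ext_A^*\alpha|^2$ is subharmonic and tends to zero at $\Sigma$, so it vanishes.

With $\hat A$ in place of $A$, the integrands in~\eqref{DN} are $w$ times smooth densities, so the finite parts exist and are polynomial. Since $F_A-F_{\hat A}=\cO(\rho^{\mu-1})$, the remaining terms are $\cO(\rho^{-1/2})$ and their integrals converge.

The derivative of $S^{\rm ren}$ in the direction $b$ is $\fp\int\langle F_A,\ext_A\dot A\rangle$, where $\dot A=\tilde b+\rho\beta+\beta'$. Here $\beta$ is smooth and local polynomial in $\bar A$, and $\beta'\in C_\mu^2$. By~\eqref{YM} each of the three contributions is an integral over $\{\rho=\varepsilon\}$. That of $\beta'$ tends to zero. In that of $\rho\beta$ we may replace $F_A$ by $F_{\hat A}$ with an error $o(1)$, so its finite part is a local polynomial.
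\end{proof}

\begin{remark}
Integration by parts gives
$$
\langle\DN(\bar A),b\rangle=-\fp\int_{\rho=\varepsilon}w\,h^{jl}\langle F_{\rho j},b_l\rangle\sqrt h\,\ext y\,.
$$
The temporal gauge $A_\rho=0$ is reached by a transformation ${\rm Id}+\cO(\rho^{\mu+1})$, which does not alter this finite part. In that gauge $F_{\rho j}=\partial_\rho A_j$. For the Poincar\'e--Einstein expansions of~\cite[Section 7]{GLWZ}, where $r=\rho$, it follows that $\DN(\bar A)$ is $-(d-3)A^{(d-3)}$ plus a local polynomial in $\bar A$.
\hfill$\blacklozenge$
\end{remark}

\section{Jacobi Fields of Abelian Solutions}\label{jacobi}

A non-abelian $\mathfrak g$ contains a copy of $\mathfrak{su}(2)$, with basis obeying $[\ee_1,\ee_2]=\ee_3$ and its cyclic permutations. After scaling the inner product, this basis is orthonormal. By uniqueness, $\mathfrak{su}(2)$-valued data give $\mathfrak{su}(2)$-valued solutions. We may therefore take $\mathfrak g=\mathfrak{su}(2)$.

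We identify $u_1\ee_1+u_2\ee_2$ with the complex form $u=u_1+iu_2$ and call such forms {\it charged}. At the solution $A_a\ee_3$, the linearization of~\eqref{YM} preserves charged forms and acts on them by
$$
\sH_a:=D^*D-i\sF\,,\qquad D:=\ext+iA_a\,,\qquad\sF u:=F_a(\,\cdot\,,u^\sharp)\,.
$$
Gauge invariance gives $\sH_aD=0$ on functions, and dually $D^*\sH_a=0$. The $\alpha$-derivative of~\eqref{fixed} is
\begin{equation}\label{weitz}
\sL_a:=\sH_a+DD^*=\nabla^*\nabla+{\rm Ric}-2i\sF\,,
\end{equation}
where $\nabla$ is coupled to $A_a$.

The difference $\sL_a-\Delta$ is $\rho$ times a first order $0$-operator. It is therefore compact from $W^{2,2}$ to $L^2$ and from $C^2_\mu$ to $C_\mu^0$. So $\sL_a$ is self-adjoint with positive essential spectrum, and we define $\ind(a)$ to be its number of negative eigenvalues. It is Fredholm of index zero on both pairs of spaces. By Lemma~\ref{conormal} it has the same kernel on both, and that kernel lies in $\cA^\mu$. If $v\in\ker\sL_a$, then $D^*DD^*v=0$, and the maximum principle gives
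$$
D^*v=0=\sH_av\,.
$$

\subsection{Electric Flux}

Let $\EE\to M$ be the vector bundle that equals $\wedge^2T^*M$ over $M_+$ and whose continuous sections near $\Sigma$ are the forms $\rho^{d-4}(\ext\rho\wedge e+\rho f)$, with $e$ and $f$ tangential and continuous up to $\Sigma$.

\begin{lemma}\label{flux}
Let $u\in\cA^\mu(U)$ with $\sL_au\in\cA^{\mu+1}(U)$. Then there is a smooth vector density $E(u)$ on $U\cap\Sigma$ such that
$$
w\sqrt h\,h^{jl}(Du)_{\rho l}-E(u)^j\in\cA^{3/4}\,.
$$
If $D^*u=0$, then $u-\rho^{d-3}e/(d-3)\in\cA^{\mu+1}$, where $e_j:=\kappa^{d-4}h_{jl}E(u)^l/\sqrt h$ on $\Sigma$. If $a=0$, then $\ext u$ is a continuous section of $\EE$. Its boundary value is $\big(e,\ext e/(d-3)\big)$ and depends continuously on $(u,\Delta u)$.
\end{lemma}

\begin{proof}
We have $D^*u\in\cA^{\mu+1}$, so the tangential part of $D^*Du=\sL_au+i\sF u-DD^*u$ lies in $\cA^{\mu+1}$. By~\eqref{ampere} with $f=Du$, we get $\partial_\rho{\mathfrak e}\in\cA^{-1/4}$. This proves the first claim.

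The equation $D^*u=0$ gives $\partial_\rho(r^{2-d}\sqrt h\,u_\rho)\in\cA^{-5/4}$, whence $u_\rho\in\cA^{\mu+1}$. Then $\partial_\rho u_j-\rho^{d-4}e_j\in\cA^\mu$, and we integrate from $\Sigma$. For the last claim, integrate $\partial_\rho f_{jl}=\partial_jf_{\rho l}-\partial_lf_{\rho j}$ from $\Sigma$.
\end{proof}

In particular $F_a$ is a continuous section of $\EE$ away from $\supp a$. Next let $u\in\cA^\mu(U)$ with $\sH_au=0=D^*u$, and let $u'\in C^\infty(M)+\cA^\mu$ have compact support in $U$ and tangential boundary value $b$. Green's formula on $\{\rho>\varepsilon\}$ gives, in the limit,
\begin{equation}\label{green}
\int\langle u,\sH_au'\rangle=\int\big(\langle Du,Du'\rangle-\langle i\sF u,u'\rangle\big)=-\int_\Sigma E(u)^j\,\overline{b_j}\,.
\end{equation}
The boundary term discarded in the first equality is $\cO(\varepsilon^{1/2})$.

\subsection{Unique Continuation}

Unique continuation from conformal infinity is due to Mazzeo~\cite{MazU}. We need a local version modulo gauge. As in Biquard's treatment of Einstein metrics~\cite{Biq}, we couple an elliptic inequality to a transport inequality.

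\begin{proposition}\label{UC}
Let $U\subset M$ be open and connected, and let $\sH_au=0=D^*u$ on $U\cap M_+$. Suppose that $u\in\cA^\mu$ and $E(u)=0$ near some point of $U\cap\Sigma$. Then $u$ is locally of the form $D\varphi$ throughout $U\cap M_+$.
\end{proposition}

\begin{proof}
Near the given point, solve $D_\rho\varphi_0=u_\rho$ with $\varphi_0|_\Sigma=0$. Then $\varphi_0\in\cA^{\mu+1}$. The form $v=u-D\varphi_0\in\cA^\mu$ is tangential and solves $\sH_av=0$. The quantity ${\mathfrak e}$ formed from $f=Dv=Du-iF_a\varphi_0$ still vanishes on $\Sigma$. If $v\in\cA^s$ with $s\geq\mu$, then~\eqref{ampere} gives $D_\rho{\mathfrak e}\in\cA^{s+4-d}$, and two integrations from $\Sigma$ give $v\in\cA^{s+2}$. So $v$ vanishes to infinite order there.

We have $Df=iF_a\wedge v$ and $D^*f=i\sF v$. With $X=\rho\partial_\rho$, the identity $v(X)=0$ gives $\nabla_Xv=\iota_Xf-v(\nabla X)$. Hence $Y=(v,\nabla v)$ obeys
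\begin{equation}\label{system}
|\nabla^*\nabla f|+|\nabla_XY|\leq C\big(|f|+|\nabla f|+|Y|\big)\,.
\end{equation}

Center the coordinates at the given point. For small $\delta$ put $\psi=\log\big((\delta^2-|y|^2)/\rho\big)$. On $\{\psi>T\}$, each covariant derivative of $\log(\delta^2-|y|^2)$ has norm $O(e^{-T})$. For $T$ large, \eqref{hess} therefore gives
$$
\nabla^2\psi(\xi,\xi)+\nabla^2\psi(\ext\psi,\ext\psi)\geq c>0\quad\mbox{whenever }\ \xi\perp\ext\psi\,,\ |\xi|=|\ext\psi|\,.
$$
This is the hypothesis of H\"ormander's Carleman estimate~\cite[Theorem 8.3.1]{Hor}, and it holds uniformly on balls of a fixed small radius. We sum that estimate with a uniform partition of unity and absorb the commutators. Writing $\|\cdot\|_\tau=\|e^{\tau\psi}\cdot\|_{L^2}$, we obtain for large $\tau$ the first of the inequalities
\begin{equation}\label{carleman}
\tau^3\|f'\|_\tau^2+\tau\|\nabla f'\|_\tau^2\leq C\|\nabla^*\nabla f'\|^2_\tau\,,\qquad\tau^2\|Y'\|_\tau^2\leq C\|\nabla_XY'\|_\tau^2\,,
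\end{equation}
for all $f',Y'$ compactly supported in $\{\psi>T+1\}$. The second follows by integration by parts, because $X\psi=-1$ and $X$ has bounded divergence. Both extend to fields that vanish to infinite order on $\Sigma$.

Apply~\eqref{carleman} to $\chi(\psi)f$ and $\chi(\psi)Y$, where $\chi$ is supported in $(T+1,\infty)$ and equals $1$ on $[T+2,\infty)$. The terms from~\eqref{system} are absorbed, and those containing derivatives of $\chi$ are $O(e^{2\tau(T+2)})$. Letting $\tau\to\infty$ gives $u=D\varphi_0$ on $\{\psi>T+2\}$.

It remains to propagate. Let $W\subset U\cap M_+$ be the open set on which $u$ has local potentials. These glue on any ball in $W$. This is clear if $F_a\equiv0$. Otherwise the harmonic form $F_a$ is non-zero on a dense set, and the equation $Du=iF_a\varphi$ makes the potentials unique.

If $W\neq U\cap M_+$, choose a small geodesic ball $\{s<s_0\}\subset W$ that touches $\partial W$ at a point $x_0\in U\cap M_+$. Here $s$ is the distance from the center. Extend the potential to a slightly larger ball by solving $D_s\varphi=u_s$. Then $v=u-D\varphi$ vanishes for $s\leq s_0$, and it obeys~\eqref{system} near $x_0$ with $X=\partial_s$. For large $K$, the weight
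$$
\psi=\exp K\big(s_0-s-{\rm dist}(\cdot,x_0)^2\big)
$$
satisfies H\"ormander's condition and $X\psi<0$ near $x_0$, so~\eqref{carleman} holds there. On $\{s\geq s_0\}$ it has a strict maximum at $x_0$. The same cutoff argument gives $v=0$ near $x_0$, a contradiction.
\end{proof}

\begin{corollary}\label{visible}
Let $\ext a\neq0$ and $v\in\ker\sL_a$. If $E(v)$ vanishes on a non-empty open subset of $\Sigma$, then $v=0$.
\end{corollary}

\begin{proof}
Here $F_a\not\equiv0$, so the local potentials are unique and $v=D\varphi$ globally. Since $\big|\ext|\varphi|\big|_g\leq|v|_g=\cO(\rho^\mu)$, the function $|\varphi|$ extends continuously to $M$ and is constant on the connected boundary. The constant is zero, because $\varphi=\varphi_0$ on the set $\{\psi>T+2\}$ above. Now $D^*D\varphi=0$, and the maximum principle gives $\varphi=0$.
\end{proof}

\section{Maxwell Fields Generated on a Patch}

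Data on any patch produce enough Maxwell fields to separate points, including points at infinity.

\begin{proposition}\label{runge}
Let $\Gamma''\subset\Sigma$ be open and non-empty.
\begin{enumerate}[(i)]
\item For every finite set $Z\subset M\setminus\overline{\Gamma''}$, the map $a\mapsto(F_a(x))_{x\in Z}$ from $\Omega^1_c(\Gamma'')$ to $\bigoplus_{x\in Z}\EE_x$ is onto.
\item Let $x\in M_+$, and let $\zeta,\zeta'$ be complex covectors at $x$ with $\zeta\cdot\zeta=\zeta\cdot\zeta'=0$. Then there is $a\in\Omega_c^1(\Gamma'')\otimes{\mathbb C}$ with $F_a(x)=0$ and $\nabla F_a(x)=\zeta\otimes(\zeta\wedge\zeta')$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\ell=T+\sum_{y\in Z\cap\Sigma}\ell_y$, where $T$ is a distributional two-form supported in $Z\cap M_+$ and $\ell_y\in\EE_y^*$. Suppose that $\ell(F_a)=0$ for all $a\in\Omega^1_c(\Gamma'')$. Define a distributional one-form on $M_+$ by
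$$
u(J):=\ell(\ext\Delta^{-1}J)\,.
$$
Testing with $J=\ext\varphi$ and with $J=\Delta J'$ gives $\ext^*u=0$ and $\ext^*\ext u=\ext^*T$. If $J$ vanishes on a fixed neighborhood of $Z$, then $|u(J)|\leq C\|J\|_{L^2}$ by Lemmas~\ref{conormal} and~\ref{flux}. So $u$ is in $L^2$ away from $Z$, the defining formula extends to such $J\in L^2$, and $u\in\cA^\mu$ near $\Gamma''$.

Choose the collar cutoff so that $\hat a$ vanishes near $Z$. By~\eqref{green},
$$
0=\ell(F_a)=-u(\ext^*\ext\hat a)=\int_\Sigma E(u)^ja_j\,.
$$
Proposition~\ref{UC}, with trivial background, shows that $S:=\ext u$ is supported in $Z\cap M_+$. Thus
\begin{equation}\label{split}
T=S+S'\,,\qquad\ext S=0\,,\qquad\ext^*S'=0\,,
\end{equation}
with $S$ and $S'$ supported at finitely many points.

We next show that each $\ell_y$ vanishes. Let $\theta_0$ be a $(d-3)$-form on $\Sigma$ supported near $y$. We seek smooth tangential forms $\alpha$ and $\theta$ with
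$$
*\,\ext\alpha=\ext\theta+\cO(\rho^\infty)\,,\qquad\alpha|_\Sigma=0\,,\qquad\theta|_\Sigma=\theta_0\,.
$$
In terms of the tangential differential $\ext_y$, the equations are $\partial_\rho\alpha=\pm w^{-1}*_h\ext_y\theta$ and $\partial_\rho\theta=\pm w*_h\ext_y\alpha$. They determine formal power series recursively, with $\alpha=\cO(\rho^{d-3})$. By Borel's lemma we may realize these by forms supported near $y$.

Then $\eta=\ext\alpha-*^{-1}\ext\theta$ vanishes to infinite order on $\Sigma$, and $\ext\Delta^{-1}\ext^*\eta=\ext\alpha$ by~\eqref{proj}. Approximate $\eta$, in every $\cA^s$, by test forms $\eta_n$ supported away from $Z$. This gives
$$
\ell_y(\ext\alpha)=\lim u(\ext^*\eta_n)=\lim S(\eta_n)=0\,.
$$
The flux of $\alpha$ corresponds to $\pm\ext\theta_0$, so near $y$ it is an arbitrary divergence-free vector density. Take it to be affine with skew linear part, in coordinates that are orthonormal at $y$. In this way $e(y)$ and $\ext e(y)$ can be prescribed freely. Hence $\ell_y=0$.

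Now consider~\eqref{split} at one point. Let $n$ be the larger of the orders of $S$ and $S'$, and let $S_n(\xi)$ and $S'_n(\xi)$ be their symbols of order $n$. Then $\xi\wedge S_n(\xi)=0=\iota_\xi S'_n(\xi)$. For real $\xi\neq0$ the two symbols are orthogonal and cannot cancel, so $n$ is at most the order of $T$. If $T$ has order zero, the symbols are constant and hence zero. This proves (i).

If $T$ has order one, its value on the jet in (ii) is, up to a constant factor, the bilinear pairing of $S_1(\zeta)+S_1'(\zeta)$ with $\zeta\wedge\zeta'$. The first term vanishes because $S_1(\zeta)$ is divisible by $\zeta$ and $\iota_\zeta(\zeta\wedge\zeta')=0$. The second vanishes because $\iota_\zeta S'_1(\zeta)=0$. So every functional that annihilates the one-jets of all $F_a$ annihilates this jet, which proves (ii).
\end{proof}

\section{The Morse Index from Boundary Data}\label{flow}

Fix $a$ and write $\sL=\sL_a$ and $K=\ker\sL$. Let $\pi$ be the orthogonal projection onto $K$, and let $G$ be the inverse of $\sL$ on $K^\perp$, extended by zero. For $\dot a\in\Omega^1_c(\Gamma)$ and $\dot A=A_{\dot a}$, Equation~\eqref{weitz} gives $\sL_{a+t\dot a}=\sL+t\sL'+t^2\sL''$, with
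\begin{equation}\label{variation}
\sL'=-2i\nabla_{\dot A}+i\,\ext^*\!\dot A-2i\dot\sF\,,\qquad\sL''=|\dot A|^2\,.
\end{equation}
For small $t$, the Schur complement of the invertible $K^\perp$ block is a Hermitian operator on $K$,
$$
m(t)=t\,m'(\dot a)+t^2q(\dot a)+O(t^3)\,,\qquad m'=\pi\sL'\pi\,,\quad q=\pi(\sL''-\sL'G\sL')\pi\,,
$$
and
\begin{equation}\label{schur}
\ind(a+t\dot a)=\ind(a)+\ind m(t)\,.
\end{equation}

We may change $\dot A$ by $\ext\varphi$, where $\varphi$ and its derivatives are bounded. This conjugates the family by $e^{it\varphi}$ and leaves $m'$ unchanged. If $m'=0$ it also leaves $q$ unchanged. Indeed, $\langle qv,v\rangle$ is then the $t^2$ coefficient of $\langle\sL_{a+t\dot a}v_t,v\rangle$ for any smooth curve with $v_0=v$ and $\sL_{a+t\dot a}v_t=O(t^2)$.

\subsection{Boundary Layers}

Choose coordinates $y$ on a ball in $\Gamma$, a real test function $\chi$ on that ball, and constant real covectors $k\neq0$ and $p$. Put
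$$
\dot a_\delta:=\delta^{(1-d)/2}\chi(y)\cos(k\cdot y/\delta)\,p\,.
$$
Boundary norms are taken with $h|_\Sigma$, and we write $p=p_\perp+s(y)k$ with $p_\perp\perp k$.

\begin{lemma}\label{layer}
As $\delta\to0$ we have $m'(\dot a_\delta)\to0$. Suppose that $\dot a'_\delta\to0$ in a fixed finite-dimensional space and that $m'(\dot a_\delta+\dot a'_\delta)=0$. Then, for $v\in K$ and $E=E(v)$,
$$
\langle q(\dot a_\delta+\dot a'_\delta)v,v\rangle\longrightarrow\int\chi^2\sigma(y;k,p,E)\,\ext y\,,
$$
where
\begin{equation}\label{symbol}
\sigma=c(y)\,|k|^{1-d}\Big(c_1|p_\perp|^2|E|^2+c_2|p_\perp(E)|^2+c_3|p_\perp|^2\frac{|k(E)|^2}{|k|^2}\Big)\,.
\end{equation}
Here $c$ is a smooth positive function, the real numbers $c_1,c_2,c_3$ depend only on $d$, and $c_1>0$.
\end{lemma}

\begin{proof}
We first find a good potential for $F_{\dot a_\delta}$. Modulo an exact form, $e^{ik\cdot y/\delta}\chi p$ equals $e^{ik\cdot y/\delta}\big(\chi p_\perp+i\delta\,\ext(\chi s)\big)$. Let ${\mathcal K}(t)$ be the exponentially decaying solution of
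$$
{\mathcal K}''+(4-d)\,t^{-1}{\mathcal K}'={\mathcal K}\,,\qquad{\mathcal K}(0)=1\,.
$$
It is a multiple of $t^{(d-3)/2}K_{(d-3)/2}(t)$; compare~\cite[Section 3.1]{GLWZ}. Put
$$
U_\delta:={\mathcal K}(|k|\rho/\delta)\,e^{ik\cdot y/\delta}\big(\chi p_\perp+i\delta\,\ext(\chi s)\big)\,,
$$
cut off at a fixed distance from $\Sigma$. In hyperbolic half-space, a tangential one-form $u$ has
$$
\Delta u=-\rho^2\big(\partial_\rho^2+(4-d)\rho^{-1}\partial_\rho+\partial_y^2\big)u-2\rho\,(\partial^ju_j)\,\ext\rho\,.
$$
The true Laplacian differs from this model, with its boundary coefficients frozen at $y$, by $\rho$ times a $0$-operator. Hence $\Delta U_\delta=e^{ik\cdot y/\delta}j_\delta$, where $j_\delta$ and all its derivatives along $\rho\partial_\rho$ and $\partial_j$ are $\cO\big(\rho(1+\rho/\delta)^{-N}\big)$ for every $N$.

Take $Z$ tangent to $\Sigma$ with $Z(k\cdot y)=1$ on the support. Since $e^{ik\cdot y/\delta}=(-i\delta Z)^Ne^{ik\cdot y/\delta}$ there, the Leibniz rule gives
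$$
\Delta U_\delta=\delta^N\sum_{l\leq N}\Lie_Z^lJ_{\delta,l}\,,\qquad J_{\delta,l}=O(\delta^{1/2})\ \mbox{ in }C^\infty_{1/2}\,.
$$
Let $R_\delta\in C^\infty_{1/2}$ solve $\Delta R_\delta=\Delta U_\delta$. By Lemma~\ref{conormal}(i), $R_\delta=\cO\big(\delta^{1/2}\rho^{1/2}(\delta/\rho)^N\big)$ for every $N\geq0$. Thus
\begin{equation}\label{remainder}
R_\delta=\cO\big(\delta(1+\rho/\delta)^{-N}\big)\quad\mbox{for every }N\,,
\end{equation}
and the same holds after applying $0$-operators.

The form $U_\delta-R_\delta$ is harmonic. It is coclosed by the maximum principle, so it solves Maxwell's equations. Put $\dot A=\delta^{(1-d)/2}\Re(U_\delta-R_\delta)$. After adding the differential of a smooth function on $M$, it differs from $A_{\dot a_\delta}$ by some $\beta\in C^\infty_{1/2}$ with $\ext^*\ext\beta=0$. Then $\beta-\ext\Delta^{-1}\ext^*\beta$ is harmonic and lies in $C^\infty_{1/2}$, so it vanishes. We may therefore use this $\dot A$ in~\eqref{variation}.

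\smallskip

We now pass to the limit. For a profile $u(y,t)$, whose components refer to an orthonormal frame of the frozen hyperbolic metric, write
$$
\Lambda^\pm_\delta u:=\delta^{(d-1)/2}e^{\pm ik\cdot y/\delta}u(y,\rho/\delta)\,.
$$
As $\delta\to0$, these forms tend weakly to zero in $L^2$ and their norms tend to the model norm of $u$. Forms with opposite signs become orthogonal. By Lemma~\ref{flux} and~\eqref{remainder}, the function $|\dot A||v|$ is bounded in $L^2$ and
$$
\sL'v=\Lambda^+_\delta f_++\Lambda_\delta^-f_-+o(1)\quad\mbox{in }L^2\,.
$$
The profiles are computed in hyperbolic space, with height $t$, from
$$
U_\pm={\mathcal K}(|k|t)e^{\pm ik\cdot y}p_\perp\,,\qquad V=\frac{t^{d-3}e}{d-3}\,,\qquad
e^{\pm ik\cdot y}f_\pm=-i\chi\big(\nabla_{U_\pm}V+\ext U_\pm(\,\cdot\,,V^\sharp)\big)\,,
$$
where $\chi$, $p_\perp$ and $e$ are frozen. Weak convergence gives $m'(\dot a_\delta)\to0$. Adding $\dot a'_\delta$ changes $|\dot A||v|$ and $\sL'v$ by $o(1)$ in $L^2$.

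Let $\Delta_{\pm k}$ be the hyperbolic Hodge Laplacian on one-forms of tangential frequency $\pm k$. It is essentially self-adjoint, and it has a positive lower bound because $d\geq4$. For smooth profiles compactly supported in $t>0$ we have $\sL\Lambda_\delta^\pm u=\Lambda^\pm_\delta\Delta_{\pm k}u+o(1)$. Such $\Delta_{\pm k}u$ are dense, $G$ is bounded, and $\pi\Lambda^\pm_\delta u\to0$. Hence $G\Lambda_\delta^\pm f_\pm=\Lambda_\delta^\pm\Delta_{\pm k}^{-1}f_\pm+o(1)$. So $\langle qv,v\rangle$ converges to the $y$-integral of
$$
\tfrac12\chi^2\big\|\,|U_+||V|\,\big\|^2-\sum_\pm\langle\Delta_{\pm k}^{-1}f_\pm,f_\pm\rangle\,,
$$
with norms taken in the variable $t$.

In $h$-orthonormal coordinates at $y$, this is $\chi^2$ times a positive factor times a universal function of $(k,p_\perp,e)$. That function is $O(d-1)$-invariant, quadratic in $p_\perp$, Hermitian in $e$, and homogeneous of degree $1-d$ in $k$. Invariance under the stabilizer of $k$ forces the form~\eqref{symbol}. Finally, if $e$ is orthogonal to both $k$ and $p_\perp$, then $\nabla_{U_\pm}V=0$ and $\ext U_\pm(\,\cdot\,,V^\sharp)=0$. Only the positive term remains, so $c_1>0$.
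\end{proof}

The next proposition compares the two manifolds. It will show that corresponding eigenvalues cross zero in the same direction.

\begin{proposition}\label{sign}
Let $a\in\Omega^1_c(\Gamma)$ with $\ext a\neq0$, and let $v_i\neq0$ lie in the kernel of $\sL_a$ on $M_i$. Suppose that, for some real $\tau$, we have $E(v_2)=\tau E(v_1)$ on $\Gamma$ and
$$
\langle q_2(\dot a)v_2,v_2\rangle=\tau\langle q_1(\dot a)v_1,v_1\rangle
$$
for all $\dot a\in\Omega^1_c(\Gamma)$ with $m_1'(\dot a)=0=m'_2(\dot a)$. Then $\tau>0$.
\end{proposition}

\begin{proof}
By Corollary~\ref{visible}, $\tau\neq0$ and $E:=E(v_1)$ is non-zero at some $y\in\Gamma$. The linear map $(m'_1,m_2')$ has finite rank, so a single correction $\dot a'_\delta$ serves in Lemma~\ref{layer} for both manifolds. Since $\chi$ is arbitrary and $\sigma$ is quadratic in $E$, we get
\begin{equation}\label{proportional}
\tau\,\sigma_2(y;k,p,E)=\sigma_1(y;k,p,E)\quad\mbox{for all }k\neq0\mbox{ and }p\,.
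\end{equation}

The right side is not identically zero. Indeed, for fixed $k$ and $p_\perp\neq0$, it is the pairing of $\Re(E\otimes\bar E)$ with a symmetric tensor, which is non-zero because $c_1>0$ and $d-1\geq3$. The tensor $\Re(E\otimes\bar E)$ has positive trace and rank at most two. Its orthogonal conjugates therefore span all symmetric tensors, so the pairing is non-zero after some rotation of $(k,p)$.

Fix $p$ for which~\eqref{proportional} is non-trivial. By~\eqref{symbol}, $\sigma_i=|k|_i^{-d-3}P_i(k)$ with $P_i$ a non-zero quartic polynomial. So
$$
\tau^2P_2^2\,|k|_1^{2(d+3)}=P_1^2\,|k|_2^{2(d+3)}\,.
$$
The quadratic form $|k|_1^2$ is irreducible, and its $(d+3)$rd power cannot divide $P_1^2$. Hence the two boundary metrics are proportional at $y$. Equation~\eqref{symbol} now shows that $\sigma_2$ is a positive multiple of $\sigma_1$, so $\tau>0$.
\end{proof}

\subsection{Continuation to Strong Fields}

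\begin{proof}[Proof of Theorem~\ref{indices}]
Both indices vanish for small $a$. It therefore suffices to fix $a_0\in\Omega_c^1(\Gamma)$ with $\ext a_0\neq0$ and to show that $\ind_1(\lambda a_0)-\ind_2(\lambda a_0)$ is constant for $\lambda$ near $1$. In this proof all linear algebra is over ${\mathbb R}$, and $E\cdot b:=\Re\int_\Sigma E^j\overline{b_j}$.

Let $B$ and $B'$ be finite-dimensional spaces of charged one-forms, compactly supported in $\Gamma$ and $\Gamma'$ respectively. On either manifold, the charged linearization of~\eqref{fixed} at $(\bar A,\alpha)=(a\ee_3,0)$ is
\begin{equation}\label{linearized}
\sL_au+\sH_ab^\flat=0\,,\qquad(b,u)\in B\times C^2_\mu\,,
\end{equation}
where $b^\flat$ is the derivative of $A^\flat$ in the direction $b$. Let $\cV(a)$ be the space of solutions. Let $n_a(b,u)\in(B')^*$ be the derivative of the first finite part in~\eqref{DN}. By Proposition~\ref{existence}, these operators are defined for all $a$ and are polynomial in $a$. For $v\in\ker\sL_a$, Equation~\eqref{green} gives
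\begin{equation}\label{pairings}
\Re\langle v,\sH_ab^\flat\rangle=-E(v)\cdot b\,,\qquad n_a(0,v)(b')=-E(v)\cdot b'\,.
\end{equation}

Consider the following two conditions: the operator in~\eqref{linearized} maps onto $C_\mu^0$, and $u\mapsto(\sL_au,n_a(0,u))$ is injective. Both are open in $a$. By~\eqref{pairings} and Corollary~\ref{visible}, they hold at any given point of the segment $[0,a_0]$ once $B$ and $B'$ are large enough. By compactness we can choose $B$ and $B'$ so that they hold on the whole segment, on both manifolds. Let $K_i$ be the kernel of $\sL_{a_0}$ on $M_i$. Enlarge $B$ so that any difference $E(v_1)-E(v_2)$, with $v_i\in K_i$, that annihilates $B$ vanishes on $\Gamma$.

Let $\dot a\in\Omega^1_c(\Gamma)$, and let $a$ range over a small connected neighborhood of the segment in the span of $a_0$ and $\dot a$. The spaces $\cV_i(a)$ form a real-analytic vector bundle of rank $\dim B$, and $(b,u)\mapsto(b,n_a(b,u))$ embeds it in $B\times(B')^*$. For small $a$, the image is the graph of the derivative of $\DN_i$ at $a\ee_3$. By hypothesis, $\DN_1-\DN_2$ is a polynomial on the finite-dimensional space of data in question. Subtract the derivative of this polynomial from $n_a$ on $M_1$, which does not affect~\eqref{pairings}. The two images then agree for small $a$, and by analyticity they agree throughout. We obtain analytic isomorphisms
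\begin{equation}\label{iso}
\cV_1(a)\longrightarrow\cV_2(a)
\end{equation}
that preserve $b$. At $a=a_0$ the isomorphism does not depend on $\dot a$.

Now take $a=a_0+t\dot a$ with $t$ small. Solving the $K_i^\perp$ part of~\eqref{linearized} identifies $\cV_i(a)$ with
$$
\{(b,z)\in B\times K_i\ |\ m_i(t)z+\beta_i(t)b=0\}\,,
$$
where $\beta_i(0)b=\pi\sH_{a_0}b^\flat$ and $\beta_i(0)$ is onto. At $t=0$ the projection of this space to $B$ is $\ker\beta_i(0)$, so these two kernels coincide. Fix a complement $B_0$. Both $\beta_i(t)$ restrict to isomorphisms on $B_0$, and we put $P(t)=\beta_2(t)\big(\beta_1(t)|_{B_0}\big)^{-1}$. Note that $\beta_2(0)=P(0)\beta_1(0)$ on all of $B$.

The solutions with $b\in B_0$ are parametrized by $z$. So~\eqref{iso} gives isomorphisms $Q(t):K_1\to K_2$ with $m_2Q=Pm_1$. Setting $T=Q^*P$, we have
\begin{equation}\label{congruence}
Q(t)^*m_2(t)Q(t)=T(t)\,m_1(t)\,,
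\end{equation}
where $Q(0)$ and $T(0)$ do not depend on $\dot a$.

Every real eigenvalue $\tau$ of $T(0)$ is positive. To see this, let $T(0)^*v_1=\tau v_1$ with $v_1\neq0$, and put $v_2=Q(0)v_1$. Then $\Re\langle v_2,\beta_2(0)b\rangle=\tau\Re\langle v_1,\beta_1(0)b\rangle$ for $b\in B$. By~\eqref{pairings} and the choice of $B$, this says that $E(v_2)=\tau E(v_1)$ on $\Gamma$. If $m_1'(\dot a)=0=m'_2(\dot a)$, the $t^2$ term of~\eqref{congruence} gives $\langle q_2v_2,v_2\rangle=\tau\langle q_1v_1,v_1\rangle$. So Proposition~\ref{sign} applies.

It follows that $1-s+sT(t)$ is invertible for $0\leq s\leq1$ and small $t$. For fixed $t$, the symmetric operators
$$
(1-s)\,m_1+s\,Q^*m_2Q=(1-s+sT)\,m_1
$$
all have the same kernel, and hence the same index. Thus $\ind m_1(t)=\ind m_2(t)$. Taking $\dot a=a_0$ and using~\eqref{schur} completes the proof.
\end{proof}

\section{Asymptotics of the Morse Index}\label{asymptotics}

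We use the following theorem of Demailly~\cite{Dem}; see also~\cite{CdV}. Let $W$ be a relatively compact smooth domain in a Riemannian $d$-manifold, and let $A$ be a smooth real one-form with $F=\ext A$. Let $N_\lambda(t)$ count the Dirichlet eigenvalues on $W$ of the scalar operator $(\ext+i\lambda A)^*(\ext+i\lambda A)$ that are at most $\lambda t$. Then, for all $t$ outside a countable set,
\begin{equation}\label{demailly}
\lambda^{-d/2}N_\lambda(t)\longrightarrow\int_W\nu_F(t)\,\Vol
\end{equation}
as $\lambda\to\infty$ through the integers.

Counting terms in~\eqref{landau} gives $\nu_F(t)\leq Ct_+^{d/2}$, uniformly in $F$. So $0\leq\Phi(F)\leq C|F|^{d/2}$. As $\Phi$ is homogeneous of degree $d/2$, the density $\Phi(F)\,\Vol$ is conformally invariant. In particular $I(a)$ may be computed with $g$, and it is finite.

\begin{proof}[Proof of Theorem~\ref{weyl}]
Write $F=F_a$, so that $|F|\leq C\rho^2$. By~\eqref{weitz}, the quadratic form of $\sL_{\lambda a}$ is
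\begin{equation}\label{form}
Q_\lambda(u)=\|\nabla u\|^2+\langle{\rm Ric}\,u,u\rangle-\lambda\langle2i\sF u,u\rangle=\|Du\|^2+\|D^*u\|^2-\lambda\langle i\sF u,u\rangle\,,
\end{equation}
with $\nabla$ and $D$ coupled to $\lambda A_a$. Put $n_F(t)=\sum_\theta\nu_F(\theta+t)$, where $\theta$ runs over the $d$ eigenvalues of $2i\sF$. For generic $F$, every eigenvalue except $2\bb_1$ is smaller than $\sum_j\bb_j$. So $n_F$ is continuous at $t=0$, with value $\Phi(F)$.

\smallskip
Consider first a relatively compact smooth domain $W\subset M_+$, and let $\eta>0$. On a small enough subdomain, choose a unitary frame in which $2i\sF$ is within $\eta$ of a constant diagonal matrix. In this frame $\nabla=\ext+i\lambda A_a+O(1)$. So $Q_\lambda$ lies between two direct sums of scalar magnetic forms, up to factors $1\pm\eta$ and errors $(\lambda\eta+C_\eta)\|u\|^2$. We apply~\eqref{demailly} to each summand.

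For a lower bound on the index, use disjoint subdomains that fill all but an arbitrarily small part of $W$. For an upper bound, use a finite cover whose total volume is arbitrarily close to that of $W$, together with the localization formula
\begin{equation}\label{IMS}
Q_\lambda(u)=\sum_jQ_\lambda(\chi_ju)-\int\sum_j|\ext\chi_j|^2|u|^2\,,\qquad\sum_j\chi_j^2=1\,.
\end{equation}
Thus every limit point of $\lambda^{-d/2}$ times the Dirichlet index on $W$ lies between $\int_Wn_F(-C\eta)$ and $\int_Wn_F(C\eta)$. By dominated convergence the limit is $\int_W\Phi(F)$. It is unchanged if a fixed multiple of $\|u\|^2$ is subtracted from $Q_\lambda$. Exhausting $M_+$ gives the required lower bound for $\ind(\lambda a)$.

\smallskip
Near $\Sigma$ we use the inequality of Donnelly and Xavier~\cite{DX}, whose proof is insensitive to the connection. For a real vector field $X$, integrating the divergence of $\Re\big(u(X)\bar u^\sharp\big)-\frac12|u|^2X$ gives
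$$
\int\Big(\tfrac12|u|^2\operatorname{div}X-\Re\nabla X(u,\bar u)\Big)\leq C\int|X||u|\big(|Du|+|D^*u|\big)\,.
$$
Take $X=\nabla\psi_0$. By~\eqref{hess}, the left integrand is at least $\big(\frac{d-3}2\kappa^2-C\rho\big)|u|^2$. So $\|u\|^2\leq C(\|Du\|^2+\|D^*u\|^2)$ for $u$ supported close to $\Sigma$, uniformly in $\lambda$. A convex combination of the two expressions in~\eqref{form} now gives, for such $u$ and a fixed $c>0$,
\begin{equation}\label{coercive}
Q_\lambda(u)\geq c\|\nabla u\|^2+2c\|u\|^2-C\lambda\int\rho^2|u|^2\,.
\end{equation}

Put $\rho_j=\varepsilon R^{-j}$. Choose a partition as in~\eqref{IMS}, with $\chi_0$ supported in $\{\rho>\rho_1\}$ and $\chi_j$ supported in the shell $\{\rho_{j+1}<\rho<\rho_{j-1}\}$ for $j\geq1$. If $R$ is large, independently of $\varepsilon$, we can arrange that $\sum|\ext\chi_j|^2\leq c$.

By~\eqref{coercive}, the $j$th shell contributes nothing to the index unless $\Lambda_j:=C'\lambda\rho_j^2\geq1$. In that case it contributes at most the number of Dirichlet eigenvalues of $\nabla^*\nabla$ below $\Lambda_j$. By Kato's inequality the Dirichlet heat kernel of $\nabla^*\nabla$ is dominated by the scalar heat kernel of $\go$, which is at most $Ct^{-d/2}$ for $t\leq1$. The shell has volume at most $C\rho_j^{1-d}$. Taking the heat trace at $t=1/\Lambda_j$ bounds the contribution by
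$$
C\Lambda_j^{d/2}\rho_j^{1-d}\leq C\lambda^{d/2}\rho_j\,.
$$
The shells therefore contribute at most $C\varepsilon\lambda^{d/2}$ in total. Hence $\limsup\lambda^{-d/2}\ind(\lambda a)\leq I(a)+C\varepsilon$, and we let $\varepsilon\to0$.
\end{proof}

Let $\hat\Phi$ be the tempered distribution on bivectors defined by $\int\Phi\,\varphi\,\ext F=\big\langle\hat\Phi,\int e^{i\omega(F)}\varphi(F)\,\ext F\big\rangle$. Apart from invariance, homogeneity and the bound above, we need only the following property of $\Phi$.

\begin{lemma}\label{orbit}
The support of $\hat\Phi$ contains an $SO(d)$-orbit that spans $\wedge^2{\mathbb R}^d$.
\end{lemma}

\begin{proof}
Work on the open set where $F$ has maximal rank and the $\bb_j$ are distinct. There $(\bb_1,\dots,\bb_s)$ is a submersion, and the brackets in $\nu_F(2\bb_1)$ vanish on a locally finite family of distinct hypersurfaces. Near a general point of the hypersurface $\bb_1=3\bb_2+\bb_3+\dots+\bb_s$, exactly one term is not smooth. It has a jump if $d$ is even and a square root singularity if $d$ is odd. So $\Phi$ is not a polynomial, and the invariant set $\supp\hat\Phi$ contains some $\omega\neq0$. For $d\geq5$ its orbit spans, by irreducibility.

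For $d=4$ we need $\omega$ with non-zero self-dual and anti-self-dual parts. If there were none, a power of $|\omega^+|^2|\omega^-|^2$ would annihilate $\hat\Phi$. Then $(\Delta_+\Delta_-)^N\Phi=0$ for some $N$, where $\Delta_\pm$ are the Laplacians in the variables $F^\pm$. But $\Phi$ jumps across $|F^+|=2|F^-|$, which is part of the hypersurface $\bb_1=3\bb_2$ and is non-characteristic for this operator. This is impossible.
\end{proof}

\section{Recovering the Bulk}\label{bulk}

Assume the hypothesis of Theorem~\ref{rigidity}, and fix a non-empty open set $\Gamma_0\Subset\Gamma$. Choose a sequence $a_n\in\Omega^1_c(\Gamma_0)$ with $\|a_n\|_{C^n}\leq2^{-n}$. We require that, for every open $\Gamma''\subset\Gamma_0$, the $a_n$ supported in $\Gamma''$ span a dense subspace of $\Omega^1_c(\Gamma'')$.

\subsection{The Poisson Embedding}

On either manifold, define
$$
\cP:\wedge^2TM_+\longrightarrow\ell^2\,,\qquad\cP(x,\omega):=\big(\omega(F_{a_n}(x))\big)_n\,.
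$$
This map is smooth. By Proposition~\ref{runge}(i) it is injective on each fiber.

It is an immersion where $\omega\neq0$. Indeed, a vector in the kernel of its differential gives a relation $\omega(\nabla_XF_a)+\omega'(F_a)=0$ at $x$ for all $a\in\Omega^1_c(\Gamma_0)$. Proposition~\ref{runge}(ii) yields $\zeta(X)\,\omega(\zeta\wedge\zeta')=0$. If $X\neq0$, then $\zeta(X)\neq0$ for a dense set of null $\zeta$, and the corresponding forms $\zeta\wedge\zeta'$ span all two-forms. So $X=0$, and then $\omega'=0$.

We say that $\xi\in\ell^2$ is {\it located at} $x\in M$, with {\it polarization} $\omega\in\EE_x^*$, if $\xi_n=\omega(F_{a_n}(x))$ whenever $x\notin\supp a_n$. For interior $x$ this means that $\xi=\cP(x,\omega)$. Apply Proposition~\ref{runge}(i) to a small patch in $\Gamma_0$ whose closure avoids the points concerned. This gives the following facts.
\begin{enumerate}[(a)]
\item If vectors located at finitely many distinct points have sum zero, then all their polarizations vanish.
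\item If $\xi^{(j)}\to\xi$ and $\xi^{(j)}$ is located at $x_j\to x$, then $\xi$ is located at $x$ and the polarizations converge.
\item If $\cP_1(x,\omega)$, with $\omega\neq0$, is located at a point of $M_2$, then its polarization there is non-zero and the point is unique.
\end{enumerate}
For (b), note that finitely many $F_{a_n}$ with $x\notin\supp a_n$ form a continuous frame of $\EE$ near $x$. For (c), a zero polarization would make $\omega$ annihilate all fields on $M_1$ generated on a small patch. Uniqueness then follows from (a).

\begin{proposition}\label{located}
If $z_0=(x_0,\omega_0)$ lies over the interior of $M_1$ and $0\neq\omega_0\in\supp\hat\Phi$, then $\xi_0=\cP_1(z_0)$ is located at a point of $M_2$.
\end{proposition}

\begin{proof}
Let $\gamma_n$ be independent standard Gaussian variables and put $a=\sum\gamma_na_n$. Almost surely this converges in $C^\infty$ and $\ext a\neq0$. On either manifold, $F_a(x)$ is a non-degenerate Gaussian two-form for each interior $x$. By Fubini's theorem, almost surely it is generic for almost every $x$. Theorem~\ref{weyl} gives $I_1(a)=I_2(a)$ almost surely. So the function
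$$
J(\xi):={\bf E}\big[I(a)e^{-i\langle\xi,\gamma\rangle}\big]=\int_{M_+}J_x(\xi)\,\Vol(g)\,,\qquad J_x(\xi):={\bf E}\big[\Phi(F_a(x))e^{-i\langle\xi,\gamma\rangle}\big]\,,
$$
on $\ell^2$ is the same for both manifolds. Here $\Phi$ is computed with $g$, so ${\bf E}\,\Phi(F_a(x))$ is bounded uniformly in $x$.

Split $\xi$ into its components along and orthogonal to the image $\Pi_x$ of $\cP(x,\cdot)$. The pairing of $\gamma$ with the second component is independent of $F_a(x)$ and of the pairing with the first. Hence
\begin{equation}\label{decay}
|J_x(\xi)|\leq Ce^{-{\rm dist}(\xi,\Pi_x)^2/2}\,.
\end{equation}
Also ${\bf E}\big[e^{i\omega(F_a(x))-i\langle\xi,\gamma\rangle}\big]=e^{-|\xi-\cP(x,\omega)|^2/2}$, which is a Schwartz function of $\omega$. By the homogeneity of $\Phi$,
\begin{equation}\label{heat}
J_x(t\xi)=t^{-d/2}\big\langle\hat\Phi,e^{-t^2|\xi-\cP(x,\cdot)|^2/2}\big\rangle\,,\qquad t>0\,.
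\end{equation}

Suppose that $\xi_0$ is located at no point of $M_2$. By (b) and the compactness of $M_2$, it has positive distance from the image of $\cP_2$. By~\eqref{decay}, $J(t\xi)=O(t^{-\infty})$ as $t\to\infty$, uniformly for $\xi$ near $\xi_0$.

Now compute on $M_1$. Choose a small convex coordinate neighborhood of $z_0$ on which $\cP_1$ is bi-Lipschitz, and a cutoff $\chi$ supported there and equal to $1$ near $z_0$. By (a) and (b), $\cP_1$ stays a positive distance from $\xi_0$ on $\supp(1-\chi)$. Let $\xi$ be close to $\xi_0$. For $x$ outside the projection of $\supp\chi$ we use~\eqref{decay}. For the remaining compact set of $x$ we use~\eqref{heat}, where $1-\chi$ times the Gaussian is $O(t^{-\infty})$ in the Schwartz space. Let ${\mathcal U}$ be the distribution $\hat\Phi\,\Vol(g)$ on the total space of bivectors. We find
\begin{equation}\label{small}
\big\langle\chi\,{\mathcal U},e^{-t^2|\xi-\cP_1(\cdot)|^2/2}\big\rangle=O(t^{-\infty})\,,
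\end{equation}
uniformly for $\xi$ near $\xi_0$.

Let $N$ be the dimension of the total space, and let $\varphi$ be a test function supported very near $z_0$. Put $\xi=\cP_1(z')$ in~\eqref{small} and integrate against $t^N\varphi(z')\,\ext z'$. The substitution $z'=z+X/t$ and dominated convergence show that
$$
t^N\int\varphi(z')\,e^{-t^2|\cP_1(z')-\cP_1(z)|^2/2}\,\ext z'\longrightarrow\frac{(2\pi)^{N/2}\varphi(z)}{\det(\ext\cP_1^*\,\ext\cP_1)^{1/2}}
$$
with all $z$-derivatives on $\supp\chi$. Hence ${\mathcal U}$ vanishes near $z_0$. In a local orthonormal frame ${\mathcal U}$ is the product of $\hat\Phi$ and a positive density, so this contradicts $\omega_0\in\supp\hat\Phi$.
\end{proof}

\begin{proposition}\label{pointmap}
There are a diffeomorphism $\Psi$ from the interior of $M_1$ to that of $M_2$ and smoothly varying linear isomorphisms $\Theta(x)$ such that
\begin{equation}\label{transfer}
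F^{(1)}_a(x)=\Theta(x)\,F_a^{(2)}(\Psi(x))\quad\mbox{for all }a\in\Omega^1_c(\Gamma_0)\,.
\end{equation}
\end{proposition}

\begin{proof}
Fix an interior point $x\in M_1$, and let $\omega$ range over the orbit of Lemma~\ref{orbit}. By Proposition~\ref{located} and (c), $\cP_1(x,\omega)$ is located at a unique point $y(\omega)\in M_2$. By (b) this point depends continuously on $\omega$. Every $\omega$ is a linear combination of a fixed basis chosen from the orbit, so by (a) the function $y(\omega)$ takes only finitely many values. The orbit is connected, so $y(\omega)$ is a single point $\Psi(x)$.

By linearity, $\cP_1(x,\omega)$ is located at $\Psi(x)$ for every bivector $\omega$. Its polarization defines a linear map $\wedge^2T_xM_1\to\EE^*_{\Psi(x)}$. This is injective by (c), hence bijective. Both $\Psi$ and this map are continuous by (b).

If $\Psi(x)=\Psi(x')$, choose non-zero bivectors at $x$ and $x'$ with the same polarization. They agree on all fields generated on a small patch, so $x=x'$ by Proposition~\ref{runge}(i). By invariance of domain, applied in the double of $M_2$, the continuous injection $\Psi$ has open image. It therefore misses the boundary.

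Exchanging the two manifolds gives an inverse. Thus $\cP_1=\cP_2\circ\tilde\Psi$ for a homeomorphism $\tilde\Psi$ of the bivector bundles that is linear on fibers. Both $\cP_i$ are immersions off the zero section, so $\tilde\Psi$ and its inverse are smooth. Take $\Theta$ to be its fiberwise transpose. Then~\eqref{transfer} holds for every $a_n$, and by density for every $a$.
\end{proof}

\subsection{The Metric and Its Conformal Infinity}

\begin{proof}[Proof of Theorem~\ref{rigidity}]
We first identify the metric in the interior. Take a field on $M_2$ whose one-jet at $\Psi(x)$ is as in Proposition~\ref{runge}(ii), with $\zeta\wedge\zeta'\neq0$. By~\eqref{transfer}, the corresponding field on $M_1$ vanishes at $x$ and has derivative $\Psi^*\zeta\otimes f$, where $f=\Theta(\zeta\wedge\zeta')\neq0$. Maxwell's equations give
$$
\Psi^*\zeta\wedge f=0\,,\qquad\iota_{\Psi^*\zeta}f=0\,.
$$
Together these force $\Psi^*\zeta$ to be null. So $\Psi$ preserves the complex null cones, and it is conformal.

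Identify the interiors by $\Psi$, so that $\Theta$ is an endomorphism of $\wedge^2T^*M_+$. If $\zeta'$ is also null, then $f$ is divisible by both $\zeta$ and $\zeta'$. So $\zeta\wedge\zeta'$ is an eigenvector of $\Theta$. For $d\geq5$, these totally null two-forms form a connected spanning set. For $d=4$ they form two connected sets, which span the self-dual and the anti-self-dual forms. Hence $\Theta=\theta$ if $d\geq5$ and $\Theta=\theta+\theta'*$ if $d=4$, for functions $\theta$ and $\theta'$.

Both sides of~\eqref{transfer} are closed, and $F^{(2)}_a$ takes arbitrary values at a point. For $d\geq5$ this gives $\ext\theta\wedge F=0$ for all $F$. For $d=4$ it gives $(\ext\theta\pm\ext\theta')\wedge F^\pm=0$ for all $F^\pm$. So $\theta$ and $\theta'$ are constant. If $\Psi^*\go_2=e^{2\varphi}\go_1$ and $d\geq5$, the two equations $\ext^*F=0$ give $(d-4)\,\iota_{\nabla\varphi}F=0$ for all $F$. So $\varphi$ is constant.

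\smallskip
Next we extend $\Psi$ to the boundary. Write $\Psi^*g_2=\Omega^2g_1$. We claim that $\Omega$ and $\Omega^{-1}$ are bounded. Since $\Psi$ is proper, it is enough to consider a sequence $x_j\to x\in\Sigma_1$ with $\Psi(x_j)\to x'\in\Sigma_2$. By Proposition~\ref{runge}(i) there is an $a\in\Omega^1_c(\Gamma_0)$, supported away from $x$ and $x'$, whose flux is non-zero both at $x$ on $M_1$ and at $x'$ on $M_2$. Along the sequence $|F_a^{(i)}|_{g_i}\asymp r_i^{d-4}$, so~\eqref{transfer} gives
$$
r_1^{d-4}\asymp\Omega^2(r_2\circ\Psi)^{d-4}\,.
$$
If $d\geq5$ we also have $r_2\circ\Psi=e^{-\varphi}\Omega r_1$. In all cases $\Omega^{d-2}\asymp1$, which proves the claim.

Put $\Upsilon=\ext\log\Omega$ and compute with $g_1$. The transformation law of the Schouten tensor $P$ reads
\begin{equation}\label{schouten}
\nabla\Upsilon=\Upsilon\otimes\Upsilon-\tfrac12|\Upsilon|^2g_1+P^{g_1}-\Psi^*P^{g_2}\,.
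\end{equation}
The last two terms are bounded. So $\big|\ext(|\Upsilon|^2/\Omega)\big|\leq C|\Upsilon|$, because the cubic terms cancel. Thus $(1+|\Upsilon|^2/\Omega)^{1/2}$ has bounded gradient, and $\Upsilon$ is bounded. The Hessian of the conformal map $\Psi$ is linear in $\Upsilon\otimes\ext\Psi$. With~\eqref{schouten} this gives a closed first order system for $(\Psi,\ext\Psi,\Upsilon)$, whose coefficients are smooth up to both boundaries. All derivatives of $\Psi$ are therefore bounded, and likewise for $\Psi^{-1}$. So $\Psi$ extends to a diffeomorphism $M_1\to M_2$.

\smallskip
It remains to find the boundary values of $\Psi$. Let $d=4$, and take $a$ supported away from a boundary point and its image, with non-zero flux on $M_2$ at the latter. There $F^{(1)}_a$ and $F_a^{(2)}$ pull back to zero on the boundary, but $*F^{(2)}_a$ does not. So $\theta'=0$. In every dimension, restricting~\eqref{transfer} to the boundary now gives $\ext a=\theta\,\Psi^*\ext a$ for all $a\in\Omega^1_c(\Gamma_0)$. Shrinking the support of $a$ to a point shows that $\Psi$ is the identity on $\Gamma_0$, and then $\theta=1$. Thus
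\begin{equation}\label{pullback}
F_a^{(1)}=\Psi^*F_a^{(2)}\,,\qquad a\in\Omega^1_c(\Gamma_0)\,.
\end{equation}

Finally, $\Psi$ does not change when $\Gamma_0$ is enlarged. Indeed, suppose a conformal diffeomorphism of $M_1$ fixes an open subset of $\Sigma_1$ pointwise. On that subset its differential is the identity and $\Omega=1$. Also $\Upsilon=0$ there, the normal component by the transformation law of the mean curvature. The first order system above then forces the map to be the identity. Exhausting $\Gamma$ shows that $\Psi$ is the identity on $\Gamma$.
\end{proof}

Together with Theorem~\ref{indices}, this proves Theorem~\ref{tail}.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Psi$ be the map just constructed. For $d\geq5$ write $\Psi^*\go_2=c^2\go_1$ with $c>0$ constant, and for $d=4$ put $c=1$. Away from $\supp a$, the flux $E_i(a)$ of $A_a$ on $M_i$ is the boundary value of $*F_a^{(i)}$, regarded as a vector density. So~\eqref{pullback} gives
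$$
\Psi^*E_2(a)=c^{d-4}E_1(a)\,.
$$
The hypothesis, applied to small multiples of $a\ee_3$, gives $E_1(a)=E_2(a)$ on $\Gamma'\setminus\supp a$. Let $x\in\Gamma'$, and let $a$ be supported in a small patch of $\Gamma_0$ away from $x$ and $\Psi(x)$. The value of $E_2(a)$ at $x$ is then a fixed linear function of its value at $\Psi(x)$. By Proposition~\ref{runge}(i), $\Psi(x)=x$. So $\Psi$ is the identity on $\Gamma'$, and the same two identities give $c=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{action}]
By Proposition~\ref{existence}, the hypothesis of Theorem~\ref{tail} holds with $\Gamma'=\Gamma$. A homothety between asymptotically hyperbolic metrics is an isometry, since the sectional curvatures of both tend to $-1$. If $d=4$ and both scalar curvatures equal $-12$, then both metrics are asymptotically hyperbolic. So $\Psi^*\go_2=u^2\go_1$ with $u\to1$ at $\Sigma_1$. The Yamabe equation reads $\Delta u=2(u-u^3)$, and the maximum principle gives $u=1$.
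\end{proof}

\end{document}
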